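\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{THMX}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{Interval translation maps with prescribed translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An interval translation map is given by its translations and by the positions of its discontinuities.
We show that for \emph{every} choice of translations and almost every choice of positions, the map is of finite type, and its attractor consists of periodic intervals and circle rotations.
The exceptional positions can have full Hausdorff dimension.
\end{abstract}

\maketitle

\section{Introduction}

A map of the line which adds $a>0$ to the negative numbers and subtracts $b>0$ from the others brings every point into $[-b,a)$, where it acts as a rotation.
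No arithmetic condition on $a$ and $b$ is needed.
We show that this picture persists with any number of discontinuities and arbitrary translations, provided that the positions of the discontinuities avoid a null set.

An interval translation map (i.t.m.) is given by translation data $\gamma\in\R^d$ and position data $\beta=(\beta_1,\dots,\beta_{d-1})$, where $0=\beta_0<\beta_1<\dots<\beta_d=1$. We set
$$T_{\gamma,\beta}(x)=x+\gamma_k \pmod 1\quad\text{ for } x\in[\beta_{k-1},\beta_k).$$
The maps introduced by Boshernitzan and Kornfeld \cite{BK} are those for which no reduction modulo $1$ is needed.
In contrast with interval exchange maps, the images of the intervals may overlap. The sets $\Omega_n=T^n[0,1)$ decrease to the attractor $\Omega$.

We say that $T$ {\it induces} a self-map $\Phi$ of a half-open interval $J$ if $\Phi(x)=T^{n(x)}(x)$ for a step function $n$ with positive integer values.
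If $\Phi$ is an irrational rotation of $J$, then $\bigcup_{n\ge0}T^nJ$ is a finite union of intervals in which every orbit is dense. We call it a {\it rotational component}.
Consider the following conditions.

\begin{itemize}
\item[(F)] $T$ is of {\it finite type}: $\Omega_{n+1}=\Omega_n$ for some $n$.

\item[(R)] $T$ is of finite type, and $\Omega$ is a finite union of intervals of periodic points and rotational components.
\end{itemize}
Let $\mathcal E(\gamma)$ be the set of $\beta$ for which $T_{\gamma,\beta}$ does not satisfy (F).

\begin{THMX}
Let $d\ge2$.

(i) For every $\gamma\in\R^d$, the map $T_{\gamma,\beta}$ satisfies (R) for almost every $\beta$.

(ii) For every $\gamma\in\R^d$, the closure of $\mathcal E(\gamma)$ has Lebesgue measure zero.

(iii) There is $\gamma\in\R^d$ such that $\mathcal E(\gamma)$ has full Hausdorff dimension $d-1$.
\end{THMX}

Thus (ii) cannot be improved to a bound on the dimension.
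Parts (i) and (ii) are proved by an induction which is set up in Section~\ref{sec:gap} and carried out in Sections~\ref{sec:chain} and \ref{sec:return}. The example for (iii) is in Section~\ref{sec:ex}.

Boshernitzan and Kornfeld \cite{BK} found the first i.t.m.\ of infinite type and conjectured that (F) holds for almost every pair $(\gamma,\beta)$.
Part (ii) is the strong form of this conjecture in which the translations are prescribed. It gives the conjecture by Fubini's theorem, and $\gamma$ may equally be distributed according to any Borel measure.
The maps with $d=2$ are the double rotations. Suzuki, Ito and Aihara \cite{SIA} studied them as the discontinuity varies and showed that almost every one reduces to a rotation; see also \cite{BC,AFHS}. Our contribution in (i) and (ii) is therefore the case $d\ge3$.
Volk \cite{Vo} proved the conjecture for three intervals, and special families were treated in \cite{BT,Br}.
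For piecewise contractions, the problem with fixed branches and typical discontinuities was studied in \cite{NPR}.

The closest work for general $d$ is that of Drach, Staresinic and van Strien \cite{DSS}. They prove that (F) holds on an open dense set of pairs $(\gamma,\beta)$, and that the conjecture would imply that the typical return maps on $\Omega$ are rotations.
Their proof starts from rational translations and perturbs them, so it does not apply when $\gamma$ is fixed.

Our starting point is the argument of Kim and Marmi \cite[Lemma 2.4]{KM} for interval exchange maps: finitely many lengths leave some range of scales empty, and this splits them into big and small ones.
We apply it to the gaps which a finite orbit leaves around the discontinuities, and, as in \cite[Section 3]{KM}, we compare these gaps with close returns.
A big gap lets us remove a discontinuity from the dynamics.
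When there is no big gap, the map is close to a rotation, and a big gap appears at the scale of the error.
We also use Keane's doubling of points \cite{Ke}, and we follow the gaps of an orbit forward as in the three-gap theorem and its extension by Boshernitzan \cite{Bo}.

\section{The rotation condition and the splitting into big and small gaps}\label{sec:gap}

Here we reduce (i) and (ii) to a statement on minimal sets and prove the basic lemma on gaps.

A {\it system} is a right-continuous self-map $T$ of a finite union $X$ of circles of arbitrary lengths, with finitely many marked points $\beta_k$, at least one on each circle. Away from the marked points, $T$ is locally an orientation-preserving isometry.
Moving the marked points slightly, and extending the branches accordingly, gives a family $T_\beta$. Parameters are compared in the supremum norm.
The {\it gaps} of a finite subset of $X$ are the components of its complement.

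Replace each $x\in X$ by two points $x^-<x^+$. With the order topology we obtain a compact space $\hat X$, in which half-open intervals become clopen sets and on which $T$ acts continuously.
Minimal sets are taken in $\hat X$. The construction is symmetric, so we may reverse the orientation when convenient.
A rotational component is an open minimal set, and the periodic points form an open set.
A rotation induces rotations on arbitrarily short intervals inside any given interval. Hence, if an induced map of $T$ induces a rotation, so does $T$.

\begin{lemma}\label{minimal}
Every infinite minimal set contains one of the points $\beta_k^\pm$.
For almost every $\beta$, an infinite minimal set which contains one of $\beta_k^-$, $\beta_k^+$ contains both.
\end{lemma}

\begin{proof}
Suppose that an infinite minimal set $M$ is at distance $\varepsilon>0$ from the marked points.
Take $x\in M$ and $q$ with $T^qx=x+c$, $0<|c|<\varepsilon$.
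By induction $T^{mq}x=x+mc$ for all $m$. These points come within $|c|$ of a marked point, a contradiction.
In particular there are finitely many infinite minimal sets.

Now fix all marked points except $\beta_k=t$, and suppose that $t^+\in M$ and $t^-\notin M$.
Then $M$ remains a minimal set when $\beta_k$ is moved to a rational point $t'<t$ close to $t$. Since $t'$ and $M$ determine $t$, there are countably many such $t$.
The other side is symmetric.
The parameters in question form a Borel set, because a point lies in a minimal set exactly when it is uniformly recurrent. Fubini's theorem completes the proof.
\end{proof}

We shall prove the following by induction on $s$.
\begin{itemize}
\item[(R$_s$)] In every family of systems, for almost every $\beta$, each infinite minimal set which meets at most $s$ of the pairs $\{\beta_k^-,\beta_k^+\}$ is a rotational component.
\end{itemize}
By Lemma~\ref{minimal}, (R$_0$) is true.

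\begin{proposition}\label{reduce}
If (R$_s$) holds for all $s$, then parts (i) and (ii) of the Main Theorem hold.
\end{proposition}

\begin{proof}
Regard $T_{\gamma,\beta}$ as a system on $\R/\Z$ with marked points $\beta_0,\dots,\beta_{d-1}$.
Translating all of them by the same amount gives a conjugate map, so the normalization $\beta_0=0$ is harmless.
Thus, for almost every $\beta$, the union $Y$ of all minimal sets is open, and $TY=Y$.
Every orbit enters $Y$, so $T^n\hat X=Y$ for large $n$ by compactness. As $Y$ is then compact, (R) follows.

Let $\Gamma$ be the group generated by $1,\gamma_1,\dots,\gamma_d$.
Whether $\Omega_{n+1}=\Omega_n$ depends only on the cyclic order of finitely many points $\beta_k+g$ with $g\in\Gamma$.
This order is locally constant in $\beta$ if $\beta_j-\beta_k\notin\Gamma$ for $0\le j<k<d$.
Hence the closure of $\mathcal E(\gamma)$ lies in the union of $\mathcal E(\gamma)$ and countably many hyperplanes.
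\end{proof}

In the next lemma, $S$ is a set of $s$ indices, and only the marked points with index in $S$ are moved.
We assume that $10(\rho+\varepsilon)$ is less than the lengths of the circles, the distances between marked points, and the distance from $O$ to the marked points with index outside $S$.

\begin{lemma}\label{trap}
Let $x_0,\dots,x_n$ be an orbit segment of $T_\beta$ such that $O=\{x_0,\dots,x_{n-1}\}$ contains no marked point. Suppose that $x_n$ lies between two points of $O$ at distance $\rho$.
Suppose also that, for some $m\in S$, the gap of $O$ containing $\beta_m$ has length at least $\rho+\varepsilon$.

Then there is a cube of side $\varepsilon/(2s)$ in $\R^S$, within $2(\rho+\varepsilon)$ of $\beta$, with the following property. For each $\beta'$ in the cube, $T_{\beta'}$ has a minimal set which lies within $\rho+\varepsilon$ of $O$ and at positive distance from $\beta'_m$.
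\end{lemma}

\begin{proof}
For $k\in S$ let $(L_k,R_k)$ be the gap containing $\beta_k$, and let $\delta_k$ be its length. Circles which miss $O$ can be ignored.
Divide $(\rho,\rho+\varepsilon)$ into $s$ equal open intervals. One of them contains no $\delta_k$; let $\lambda$ be its midpoint. Put
$$S_{\rm small}=\{k\in S:\delta_k<\lambda\},\qquad S_{\rm big}=\{k\in S:\delta_k>\lambda\},$$
so that $m\in S_{\rm big}$. Choose
$$\beta'_k\in(R_k,L_k+\lambda)\ \text{ for }k\in S_{\rm small},\qquad
\beta'_k\in(L_k+\lambda,R_k)\ \text{ for }k\in S_{\rm big}.$$
These intervals have lengths $|\lambda-\delta_k|\ge\varepsilon/(2s)$, and their product contains a cube of the required size and position.

We claim that $Y=O+[0,\lambda)$ is mapped into itself by $T_{\beta'}$.
Let $y=x_i+t\in Y$.
If $T_{\beta'}$ uses at $y$ the branch which $T_\beta$ uses at $x_i$, then $T_{\beta'}y=x_{i+1}+t$.
Otherwise $y\in[R_k,L_k+\lambda)$ for some $k\in S_{\rm small}$.
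Then $y$ belongs both to $L_k+[0,\lambda)$ and to $R_k+[0,\lambda)$, and one of these two representations brings us back to the first case.
Finally $x_n+[0,\lambda)\subset Y$, since $\rho<\lambda$. This proves the claim.
The set $Y$ is at positive distance from $\beta'_m$, and we take any minimal set in it.
\end{proof}

\section{Chains of circles and the rotation condition}\label{sec:chain}

This section treats the systems for which all the gaps may have nearly the same length. Throughout it we assume (R$_{s-1}$).

A {\it chain} of $s$ circles is given by lengths $\ell_k>0$ and constants $\tau_k$, $k\in\Z/s\Z$.
For a parameter $b\in\R^s$, it is the system which sends $x\in\R/\ell_k\Z$ to
$$\tilde x+\tau_k\in\R/\ell_{k+1}\Z,$$
where $\tilde x$ is the representative of $x$ in $[b_k,b_k+\ell_k)$.
Its {\it jumps} are $\eta_k=\ell_{k+1}-\ell_k$, and we put $\eta=\max_k|\eta_k|$.
Call $b$ {\it good} if the chain induces a rotation, rational or not, on some interval.
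If $\eta=0$, every $b$ is good.

Chains will often appear in the following form. Let $E_k:[0,\ell_k)\to[0,\ell_{k+1})$ fix the points $t<a_k$ and add $\eta_k$ to the points $t\ge a_k$, where $\eta\le a_k\le\ell_k-\eta$. Then
\begin{equation}\label{model}
\Phi(t)=E_s\circ\dots\circ E_1(t)+c \pmod{\ell_1}
\end{equation}
is the return map to the first circle of the chain with $b_k=a_k$, with $\tau_k=\eta_k$ for $k<s$, and with $\tau_s=\eta_s+c$.

\begin{lemma}\label{aligned}
Let $\eta>0$, and number the circles cyclically so that the first is a shortest one.
Let $y\in\R^s$ satisfy $y_{k+1}\equiv y_k+\tau_k\pmod{\ell_{k+1}}$ for $1\le k<s$.
Then within $s\eta$ of $y$ there is a cube of side $\eta/(2s)$ in which almost every parameter is good.
In particular, there is such a cube within $\max_k\ell_k+s\eta$ of any point.
\end{lemma}

\begin{proof}
Choose $\lambda$ between $\min_k\ell_k$ and $\max_k\ell_k$, at distance at least $\eta/(2s)$ from every $\ell_k$.
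Take $b_k$ strictly between $y_k$ and $y_k+\lambda-\ell_k$, and put $J_k=[y_k,y_k+\lambda]$.
If $\ell_k<\lambda$, then $[b_k,b_k+\ell_k)\subset J_k$. If $\ell_k>\lambda$, then $J_k\subset(b_k,b_k+\ell_k)$.
By induction on $k$, an orbit leaving the first circle has its representative in $J_k$ on the $k$-th circle.
It therefore stays away from the marked point of a longest circle, and (R$_{s-1}$) applies to a minimal set in its closure.
\end{proof}

\begin{lemma}\label{porous}
There is $K=K(s)$ with the following property. If $\eta>0$, then within $K\eta$ of any $b\in\R^s$ there is a cube of side $\eta/(2s)$ in which almost every parameter is good.
\end{lemma}

\begin{proof}
Rescale so that $\eta=1$, and put $A=10s(s+3)$. By Lemma~\ref{aligned} we may assume that all $\ell_k>4A$.

Follow an orbit which avoids the marked points until the first time $n$ at which two of its points are at distance less than $A$.
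The distances in $[A,2A)$ between points of $\{x_0,\dots,x_{n-1}\}$ take at most $s+2$ values.
Indeed, such a pair bounds a gap, and its image is again such a pair unless the gap contains a marked point or has $x_{n-1}$ as an endpoint.
So some interval $(D,D+10s)\subset[A,2A]$ contains none of these distances.

Take a shortest subsegment of $x_0,\dots,x_n$ whose endpoints are at distance at most $D$, and rename it $x_0,\dots,x_q$.
We may assume that $x_q=x_0+c$ with $0\le c\le D$.
Every gap of $Z=\{x_0,\dots,x_{q-1}\}$ has length at least $c+10s$.

The chain preserves the cyclic order of $Z$ from each circle to the next. It changes only the length of the gap containing $b_k$, and changes it by $\eta_k$.
Replacing $x_q$ by $x_0$ does not affect the order either.
Hence the right neighbour of $x_i$ in $Z$ is $x_{i+p \bmod q}$, for a fixed $p$ with $0\le p<q$. If $p=0$, each gap is a whole circle.

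Follow the gap to the right of $x_0$, and let $\ell$ be its length.
After $q-p$ steps it has become an interval ending at $x_q$. Its last part $[x_0,x_q)$ has already returned to the initial gap.
The rest passes through the remaining $p$ gaps and arrives at the part of the initial gap to the right of $x_q$.
Each gap of $Z$, and so each marked point, has been met exactly once.
Thus the chain induces a map $\Phi$ of the form \eqref{model} on $[0,\ell)$, whose jumps are the original jumps in a new order. In these coordinates, the part which has already returned is kept as the last piece of length $c$ during the final $p$ steps.

The number $a_k$ is the position of the corresponding marked point in its gap. The length $\delta_k$ of that gap satisfies
$$\delta_k\ge c+10s,\qquad|\delta_k-\ell|\le V:=2A+s.$$
The description is valid for all $a_k\in[1,\delta_k-1]$.
Let $H$ be a large constant depending only on $s$. We distinguish two cases.

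Case (i): $\ell\le H$.
Apply Lemma~\ref{aligned} to $\Phi$, starting from the value $4s$ on a shortest circle and putting $y_{k+1}=y_k+\tau_k$.
The resulting cube lies in $[2s,6s+c]^s$, where our description is valid. Its distance from $b$ is at most $H+V$.

Case (ii): $\ell>H$.
Move the $a_k$, by an amount bounded in terms of $s$, until they are at least $20V$ from each other and from $0$ and $\ell$.
For all parameters within $5V$ of this one, $\Phi$ is a circle map with $s$ marked points $z_1<\dots<z_s$, each equal to some $a_k$ plus a constant.
It translates the arc following $z_i$ by a constant $v_i$ with $|v_i|\le V$. Here $v_s=c$, and the differences $v_i-v_{i-1}$ are the jumps.

If some $v_i=0$, then $\Phi$ has an interval of fixed points.
If $v_{i-1}>0>v_i$ for some $i$, then $\Phi$ is a rotation on $[z_i+v_i,z_i+v_{i-1})$.
In both situations all these parameters are good.
Otherwise every $v_i$ is positive, and every orbit crosses $z_i$ into $[z_i,z_i+v_{i-1})$.
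The passages between these intervals form a chain with lengths $v_i\le V$, with parameter $z$, and with $\eta=1$.
The last assertion of Lemma~\ref{aligned} gives the required cube.
\end{proof}

Since (R$_{s-1}$) implies the same statement for smaller indices, Lemma~\ref{porous} also applies to shorter chains. Dividing a large cube into cubes of side comparable to $K\eta$, we arrive at the next statement.

\begin{proposition}\label{chain}
Assume (R$_{s-1}$). There are $K',\kappa>0$, depending only on $s$, such that for any chain of at most $s$ circles, the good parameters fill a proportion at least $\kappa$ of every cube of side greater than $K'\eta$.
\end{proposition}

\section{Close returns and the gaps around the discontinuities}\label{sec:return}

We now deduce (R$_s$) from (R$_{s-1}$), arguing by contradiction.

If (R$_s$) fails, Lemma~\ref{minimal} gives a family of systems and a set $S$ of $s$ indices for which the following set $E$ has positive outer measure.
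A parameter $\beta$ is in $E$ if $T_\beta$ has an infinite minimal set which is not a rotational component, contains both $\beta_k^-$ and $\beta_k^+$ for $k\in S$, and contains neither for $k\notin S$.

By the Lebesgue density theorem, we can fix $\beta\in E$ at which every measurable set disjoint from $E$ has density zero.
Let $M$ be the corresponding minimal set.
Choose a small $\varepsilon_0$ such that the marked points with index outside $S$ are more than $5\varepsilon_0$ from $M$, and let $U$ be the $\varepsilon_0$-neighbourhood of $M$.
Call $\beta'$ {\it good} if $T_{\beta'}$ induces a rotation on an interval whose orbit lies in $U$.
Near $\beta$ this depends only on the coordinates in $S$, so we ignore the others and write $S=\{1,\dots,s\}$.

\begin{lemma}\label{disjoint}
A good parameter $\beta'$ with $|\beta'-\beta|<\varepsilon_0$ is not in $E$.
\end{lemma}

\begin{proof}
Suppose that $\beta'\in E$, with minimal set $M'$.
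A rotational component in $U$ would contain some $(\beta'_k)^\pm$ with $k\in S$, and so would equal $M'$.
Therefore the rotation is rational, and there is a periodic point $y$ whose orbit lies in $U$.

The orbit of each end of the maximal interval around $y$ with the same itinerary passes through a marked point.
Its index is not in $S$, because $M'$ has no periodic points.
So this interval contains $(y-3\varepsilon_0,y+3\varepsilon_0)$.
Then $(y-2\varepsilon_0,y+2\varepsilon_0)$ consists of periodic points of $T_\beta$ as well. But it meets $M$.
\end{proof}

Below we work with sequences of orbit segments. We omit the index and pass to subsequences freely.
By Lemma~\ref{disjoint} and the choice of $\beta$, we have:
\begin{itemize}
\item[($*$)] If $h\to0$, then the proportion of good parameters in a cube of side comparable to $h$, at distance $O(h)$ from $\beta$, tends to zero.
\end{itemize}

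\begin{lemma}\label{nobig}
Let $h\to0$ and $|\beta'-\beta|=O(h)$. Let $x_0,\dots,x_n$ be an orbit segment of $T_{\beta'}$ within $o(1)$ of $M$, such that $x_n$ lies between two earlier points at distance $\rho=O(h)$.
If $x_0,\dots,x_{n-1}$ avoid the marked points, then the gap which they leave around $\beta'_k$ has length at most $\rho+o(h)$ for every $k\in S$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{trap} applies with $\varepsilon$ comparable to $h$.
The minimal sets it provides lie in $U$ and meet at most $s-1$ pairs of marked points.
By (R$_{s-1}$), almost every parameter in the cube is good. This contradicts ($*$).
\end{proof}

Consider an orbit segment $x_0,\dots,x_q$ of $T_{\beta'}$, within $o(1)$ of $M$, with $x_q=x_0+c$, $c>0$, and with no two points closer than $c$.
Assume that $Z=\{x_0,\dots,x_{q-1}\}$ avoids the marked points.
For $k\in S$ let
$$W_k=(L_k,R_k)=(x_{l_k},x_{r_k})$$
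be the gap of $Z$ containing $\beta'_k$. Let $\delta_k$ be its length and $\delta=\min_k\delta_k$.
We call the segment a {\it close return} if $c<\delta$, $\delta\to0$ and $|\beta'-\beta|=O(\delta)$.

For a close return, move each $\beta'_k$ by $O(c)$ into $(L_k+c,R_k)$. The orbit then continues with the points $x_i+c$, and one of them falls in a gap $W_k$ of length $\delta$.
Lemma~\ref{nobig} gives
\begin{equation}\label{comparable}
\max_k\delta_k\le\delta+c+o(\delta).
\end{equation}

Let $g_i$ be the length of the gap of $Z$ to the left of $x_i$.
If this gap contains no marked point, it is mapped isometrically onto an interval with endpoints in $(Z\setminus\{x_0\})\cup\{x_q\}$. In that case
\begin{equation}\label{gaps}
g_i\ge\begin{cases}
g_0+c&\text{if } i=q-1,\\
g_{i+1}-c&\text{if $x_{i+1}$ is the right neighbour of $x_0$ in $Z$},\\
g_{i+1}&\text{otherwise}.
\end{cases}
\end{equation}
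Gaps containing a marked point with index outside $S$ have length bounded below. They therefore satisfy all the lower bounds which we derive from \eqref{gaps}.

\begin{lemma}\label{drift}
There is no sequence of close returns with $c=o(\delta)$.
\end{lemma}

\begin{proof}
Suppose that there is one. Then $\delta_k=\delta+o(\delta)$ by \eqref{comparable}, and every gap of $Z$ has length at least $\delta-c$ by \eqref{gaps}.
Write $(k,t)$ for $L_k+t$, and call $t$ its height.
Place the marked points at $(k,a_k)$, where $a$ ranges over a cube of side comparable to $\delta$ in which
$$\delta/4<a_1<\dots<a_s<3\delta/4$$
and all differences $a_{k+1}-a_k$ are comparable to $\delta$.

Let $\pi_L(k)$ be the index $j$ for which $l_j$ follows $l_k$ in the cyclic order of $\Z/q\Z$. Define $\pi_R$ in the same way from the $r_k$.
Take $\delta/8\le t\le7\delta/8$.
If $t<a_k$, the point $(k,t)$ follows the orbit of $L_k$ until it reaches $W_{\pi_L(k)}$.
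If $t\ge a_k$, it follows the orbit of $R_k$ until it reaches $W_{\pi_R(k)}$.
Its height changes by an amount $o(\delta)$ which depends only on $k$ and the branch.

For $0\le i\le s$ put
$$\sigma_i(k)=\begin{cases}\pi_R(k)&\text{if }k\le i,\\ \pi_L(k)&\text{if }k>i.\end{cases}$$
This map describes the motion at heights between $a_i$ and $a_{i+1}$.
The {\it speed} of a cycle of $\sigma_i$ is the total change of height along it.
All speeds are $o(\delta)$. Both $\sigma_0$ and $\sigma_s$ are cyclic permutations of speed $c$.

A cycle of speed zero gives an interval of periodic points.
If some $k$ lies on a cycle of $\sigma_{k-1}$ of speed $v>0$ and on a cycle of $\sigma_k$ of speed $v'<0$, a rotation is induced on the heights $[a_k+v',a_k+v)$ in $W_k$.
In either case the whole cube is good, against ($*$).
So neither case occurs, and for each $k$ at most one of the following definitions applies:
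\begin{align*}
F_k&=[a_k,a_k+v)&&\text{if $k$ lies on a cycle of $\sigma_{k-1}$ of speed $v>0$},\\
F_k&=[a_k+v,a_k)&&\text{if $k$ lies on a cycle of $\sigma_k$ of speed $v<0$}.
\end{align*}
We regard $F_k$ as a subset of $W_k$. In particular $F_1=[a_1,a_1+c)$.

The points of $F_k$ move by $\sigma_i$, where $i=k$ for the first definition and $i=k-1$ for the second.
They do not come back to $W_k$ on the other side of $a_k$, since that was just excluded.
Within $s$ steps they enter a cycle $C$ of $\sigma_i$, of speed $w\ne0$. They follow it until they cross $a_j$ in $W_j$ for some $j\in C$.
There are three possibilities.
\begin{itemize}
\item If $w<0$, then $C$ is not a cycle of $\pi_L$. The points arrive in $F_j$, where $j$ is the largest element of $C$ with $j\le i$.
\item If $w>0$ and $C$ has an element greater than $i$, they arrive in $F_j$, where $j$ is the smallest such element.
\item Otherwise $C$ is the cycle of $\pi_R$ and $w=c$. The points follow $Z$ with an offset which is negative at first and increases by $c$ at each turn. They arrive in $F_1$.
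\end{itemize}
In each case the height on arrival is congruent to $t+\tau$ modulo the length $|w|$ of the interval reached. Neither this interval's index nor $\tau$ depends on $t\in F_k$ or on $a$.

A periodic orbit of the map $k\mapsto j$ thus gives an induced chain of at most $s$ circles, with lengths $o(\delta)$. Its parameters are distinct coordinates of $a$, up to additive constants.
All the orbits involved stay in $U$. Proposition~\ref{chain} now contradicts ($*$).
\end{proof}

Next we construct close returns in $M$.
Fix an orbit in $M$ which avoids the marked points, and let $\rho\to0$.
Among the pairs of its points at distance less than $\rho$, choose one with the least time difference $q$. Let $c$ be its distance, and orient $X$ so that the later point is on the right.
The pair keeps its distance until a marked point separates it. This must happen, since the orbit enters $(\beta_k-c,\beta_k)$ for $k\in S$.
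Call the separated pair $x_0,x_q$.

All other distances among $x_0,\dots,x_q$ exceed $c$.
As $c\to0$ and $c\neq0$, we have $q\to\infty$, and so $\delta\to0$ by uniform recurrence in $M$.
This is a close return with $\beta'=\beta$. Renumber $S$ so that
$$0=l_1<l_2<\dots<l_s.$$
Then $\delta_1>2c$ and $\delta_k>c$ for all $k$. By Lemma~\ref{drift} and \eqref{comparable}, all $\delta_k=O(c)$.

Extend the segment formally by $x_{i+q}=x_i+c$.
For $n-m\ge q$, let $W_j(m,n)$ be the oriented interval from the last of the points $x_{l_j+iq}$ with index in $[m,n)$ to the first of the points $x_{r_j+iq}$ with index in $[m,n)$.
Suppose that all these intervals have positive length. Then $x_m,\dots,x_{n-1}$ avoid them, and $x_m,\dots,x_n$ is an orbit segment for every $\beta'\in\prod_jW_j(m,n)$.
Indeed, the other points of $Z$ are more than $c$ from $W_j$, and in the given range of indices they gain at most $c$ on the relevant endpoint.

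\begin{lemma}\label{margin}
The numbers $\delta_2-c,\dots,\delta_s-c,\ \delta_1-2c$ are all comparable to $c$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, one of them is $o(c)$ and those before it are comparable to $c$.
Put $n=l_k+q$ if it is $\delta_k-c$, and $n=2q$ if it is $\delta_1-2c$.
All the intervals $W_j(0,n)$ have length comparable to $c$. The points $x_0,\dots,x_n$ are distinct, and $x_n$ is within $o(c)$ of an earlier one.

Take the subsegment between two closest points.
Its length tends to infinity and it consists of pieces of an orbit in $M$ shifted by $O(c)$, so its gaps around the marked points tend to zero.
These gaps contain the $W_j(0,n)$.
After a change of orientation if necessary, we have a close return of the kind excluded by Lemma~\ref{drift}.
\end{proof}

\begin{lemma}\label{order}
There is $p$ with $1\le p\le s$ such that
$$r_{p+1}<\dots<r_s<r_1<\dots<r_p,\qquad
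\delta_k=\begin{cases}\delta_1+o(c)&\text{if }k\le p,\\ \delta_1-c+o(c)&\text{if }k>p.\end{cases}$$
\end{lemma}

\begin{proof}
Lemma~\ref{nobig}, applied to $x_0,\dots,x_{l_k+q}$, gives
\begin{equation}\label{first}
\delta_1-c\le\delta_k+o(c),\qquad\delta_j\le\delta_k+o(c)\ \text{ for }j>k.
\end{equation}

Now consider the segment $x_{r_k},\dots,x_{l_k+2q}$.
Its last point $L_k+2c$ lies between $L_k+c$ and $R_k$, or between $R_k$ and $R_k+c$.
Writing $[\,\cdot\,]$ for the indicator of a condition, the length of $W_j(r_k,l_k+2q)$ is
$$d_{jk}=\delta_j-c-c\,[j<k]+c\,[r_j<r_k].$$
If $d_{jk}>0$ for all $j$, Lemma~\ref{nobig} gives
\begin{equation}\label{second}
d_{jk}\le\max(\delta_k-c,\,c)+o(c)\quad\text{ for all }j.
\end{equation}

Let $p$ be the largest index with $r_1<\dots<r_p$.
For $k\le p$ all the $d_{jk}$ are positive.
For $1<k\le p$ we have $d_{1k}=\delta_1-c$, so \eqref{first}, \eqref{second} and Lemma~\ref{margin} give $\delta_k=\delta_1+o(c)$.

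Suppose that $p<s$. Then $d_{p+1,p}=\delta_{p+1}$, so $\delta_{p+1}\le\delta_1-c+o(c)$.
By \eqref{first}, $\delta_k=\delta_1-c+o(c)$ for all $k>p$.

Let $k>p$, and assume inductively that $r_{p+1}<\dots<r_{k-1}$ are the smallest of the $r_j$.
Then $d_{jk}=\delta_j-c>0$ for $p<j\le k$. For $j\le p$ and for $j>k$ we have
$$d_{jk}=\delta_1-2c+c\,[r_j<r_k]+o(c)>0.$$
The right side of \eqref{second} is $\max(\delta_1-2c,c)+o(c)$. By Lemma~\ref{margin}, this is less than $\delta_1-c$ by an amount comparable to $c$.
Hence $r_k<r_j$ for all these $j$, which completes the induction.
\end{proof}

\begin{proposition}\label{step}
(R$_{s-1}$) implies (R$_s$).
\end{proposition}

\begin{proof}
We keep the notation above and derive a contradiction.
Place the marked points at $L_k+a_k$, with $c/4<a_k<3c/4$.

Let $0\le t<a_k$. All gaps of $Z$ are longer than $c$, so $L_k+t$ follows the orbit of $L_k$.
It reaches $L_{k+1}+t$ if $k<s$, and $L_1+c+t$ if $k=s$.

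Let $0<t\le\delta_k-a_k$, and take indices in $S$ modulo $s$.
If $k\ne p$, then \eqref{gaps} and Lemma~\ref{order} give $g_i\ge\delta_k-o(c)$ for $r_k<i<r_{k+1}$.
So $R_k-t$ follows the orbit of $R_k$ and reaches $R_{k+1}-t$.
For $k=p$ they give
$$g_i\ge\delta_p-c-o(c)\ \text{ for }0\le i<r_{p+1},\qquad g_i\ge\delta_p-o(c)\ \text{ for }r_p<i<q.$$
So $R_p-t$ reaches $x_q-t$. If $t\le c$, this point is in $[L_1,L_1+c)$. If $t>c$, it goes on to $R_{p+1}-(t-c)$.

Put $\ell_k=\delta_k$ for $k\le p$ and $\ell_k=\delta_k+c$ for $k>p$.
For $k>p$, let the last piece of length $c$ in $[0,\ell_k)$ represent the points which have already returned to $[L_1,L_1+c)$.
The rules just obtained say exactly that the map \eqref{model} is induced on $[L_1,R_1)$.
By Lemma~\ref{order} its jumps are $o(c)$, while $a$ ranges over a cube of side $c/2$. The corresponding parameters are within $O(c)$ of $\beta$, and all the orbits stay in $U$.
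Proposition~\ref{chain} contradicts ($*$).
\end{proof}

Propositions~\ref{reduce} and \ref{step} prove parts (i) and (ii) of the Main Theorem.

\section{Examples}\label{sec:ex}

Let $d=2$ and write $b=\beta_1$.
First take $\gamma=(v,2v)$, with $v>0$ small and irrational, and $b\in(1/3,2/3)$.
The return map to $[b,b+v)$ is the rotation by $-1$ modulo $v$.
If the residue of $1-b$ modulo $2v$ lies in $(0,v)$, both discontinuities are interior to the rotational component.
So for resonant $\gamma$ a minimal set can contain several discontinuities for an open set of positions. This is the kind of situation handled in Section~\ref{sec:chain}.

We turn to (iii). It is enough to treat $d=2$, since for larger $d$ we can take $\gamma_2=\dots=\gamma_d$.
Let $N$ be a large integer. Put $Q_0=1$, $\gamma^{(0)}=(0,0)$ and
$$Q_{n+1}=(2Q_n)^{n+N},\qquad\gamma^{(n+1)}=\gamma^{(n)}+\frac{(1,2Q_n)}{Q_{n+1}},\qquad\gamma=\lim_{n\to\infty}\gamma^{(n)}.$$
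We write $Q=Q_n$ and $Q'=Q_{n+1}$. Implied constants are absolute.

Every orbit of $T_{\gamma^{(n)},b}$ is eventually periodic, with period at most $Q$.
A {\it band} is the orbit of a maximal interval of periodic points with the same itinerary, and its width is the length of that interval.
Its left edge passes through $0^+$ or $b^+$, and its right edge through $0^-$ or $b^-$. Different bands do not share any of these four points.
Its {\it visit vector} $\nu\in\Z^2$ counts the visits to $[0,b)$ and $[b,1)$ in one period.

Call $I=(m/Q,(m+1)/Q)$ {\it active at level} $n$ if, for $b\in I$, there are two bands with linearly independent visit vectors: a band $A$ with edges through $0^+$ and $b^-$, and a band $B$ with edges through $b^+$ and $0^-$.
The interval $(0,1)$ is active at level $0$.
On an active interval the itineraries of $A$ and $B$ are constant, and their widths $w_A,w_B$ are affine in $b$ with slopes $1$ and $-1$.
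Both widths are at least $1/(3Q)$ on the closed middle third $I^*$ of $I$.

Let $b\in I^*$, and let $e$ be either $\gamma^{(n+1)}-\gamma^{(n)}$ or $\gamma-\gamma^{(n)}$. Both coordinates of $e$ are positive.
The numbers $v_A=\nu_A\cdot e$ and $v_B=\nu_B\cdot e$ lie in $[1/Q',3Q^2/Q']$. They are different, because $(\nu_A-\nu_B)\cdot(1,2Q)$ is a nonzero integer.

Under $T_{\gamma^{(n)}+e,b}$, a point of $[0,v_B)$ follows the itinerary of $A$ and advances by $v_A$ in each period, until it crosses $b$ into $[b,b+v_A)$.
It then follows $B$ and advances by $v_B$ in each period, until it crosses $0$ into $[0,v_B)$.
The numbers of periods are $w_A/v_A+O(Q^2)$ and $w_B/v_B+O(Q^2)$.
In the basis $\nu_A,\nu_B$, the visit vector of such a round is therefore
\begin{equation}\label{round}
\left(\frac{w_A}{v_A}+O(Q^4),\ \frac{w_B}{v_B}+O(Q^4)\right).
\end{equation}

\begin{lemma}\label{children}
There is an absolute constant $C$ such that every subinterval of $I^*$ of length $CQ^6/Q'$ contains an interval active at level $n+1$.
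\end{lemma}

\begin{proof}
Take a band of $T_{\gamma^{(n+1)},b}$ with $b\in I^*$. Its left edge $Z$ passes through $0$ or $b$, so it consists of rounds as above.
Let $(L,R]$ and $(L',R']$ be the intervals between consecutive points of $Z$ which contain $0$ and $b$. Their lengths lie between $1/Q'$ and $3Q^2/Q'$.
For a new position $b'$, the band continues as the union of the orbits $Z+x$ with $0\in(L,R]+x$ and $b'\in(L',R']+x$.

As $b'$ increases, the band therefore survives up to a multiple of $1/Q'$ which is at most $b+6Q^2/Q'$.
On the last interval of length $1/Q'$ before this value, its width is less than $1/Q'$ and its edges pass through $(b')^+$ and $0^-$.
The map preserves residues modulo $1/Q'$, so there is a second band on this interval.
Its edges must pass through $0^+$ and $(b')^-$, and hence it survives longer than the first.
The interval is active unless the two visit vectors are parallel.

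Repeat the argument with the second band, and so on.
Until an active interval is met, all the visit vectors have the same direction.
But the ratio of the two coordinates in \eqref{round} strictly increases when $b$ increases by a large multiple of $Q^6/Q'$.
\end{proof}

By Lemma~\ref{children}, we can choose in each $I^*$ a number $m_{n+1}\asymp Q_{n+1}/Q_n^7$ of intervals active at level $n+1$, separated by at least $\varepsilon_{n+1}=CQ_n^6/Q_{n+1}$.
The middle thirds of the chosen intervals are nested and define a Cantor set $\mathcal K$.
For a construction with $m_n\ge2$ subintervals at step $n$ and decreasing separations $\varepsilon_n$, the bound in \cite[Example 4.6]{Fa} reads
$$\dim_H\mathcal K\ge\liminf_{n\to\infty}\frac{\log(m_1\cdots m_n)}{-\log(m_{n+1}\varepsilon_{n+1})}.$$
Here $m_{n+1}\varepsilon_{n+1}\asymp1/Q_n$ and $\log m_n/\log Q_n\to1$, so $\dim_H\mathcal K=1$.

It remains to show that $\mathcal K\subset\mathcal E(\gamma)$.
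Suppose that $b\in\mathcal K$ and that $T=T_{\gamma,b}$ is of finite type.
Then $\Omega$ is a finite union of half-open intervals, on which $T$ preserves Lebesgue measure.

Fix a large $n$ and take $e=\gamma-\gamma^{(n)}$. Assume that $v_A<v_B$; the other case is symmetric.
Put $J=[b+w_B/4,b+w_B/2)$.
Every point of $J$ reaches $[0,v_B)$. From then on it visits $J$ only inside the intervals
$$[b+jv_B,\ b+jv_B+v_A),\qquad j\ge0,$$
and in each round it visits every one of them that is contained in $J$.
By Poincar\'e recurrence, $\Omega\cap J$ lies in the union of these intervals. It meets each one contained in $J$, because every orbit enters $\Omega$.
Hence $\Omega$ has at least $w_B/(4v_B)-2$ components.
This number tends to infinity with $n$, a contradiction. Part (iii) is proved.

\end{document}
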